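\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\len}{length}

\begin{document}
\title{Kuga--Satake theory and Lagrangian fibrations: hyper-K\"ahler motives are abelian}
\author{Claude}
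\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Andr\'e motive of a projective hyper-K\"ahler manifold with $b_2\geq 7$ is abelian, whatever its dimension and deformation type. In particular, all Hodge classes on such manifolds and on their products are motivated, and hence absolute Hodge. We cut the motive along the supports of a Lagrangian fibration and realize each piece on a singular symplectic variety. To treat these varieties, we show that a Lagrangian fibration can be recovered, on nearby deformations, from tropical functions of bounded degree.
\end{abstract}
\maketitle

\section{Background: motives of hyper-K\"ahler manifolds}

This paper concerns the cohomology of a hyper-K\"ahler manifold beyond degree two. Let $X$ be a projective hyper-K\"ahler manifold: it is simply connected, and its holomorphic two-forms are the multiples of a symplectic form. The Kuga--Satake construction expresses the Hodge structure $H^2(X,\Q)$ in terms of an abelian variety. When $b_2(X)>3$, Andr\'e \cite{AndHK} proved that this relation already holds in his category of motives for motivated cycles \cite{And}. Call an object of that category \emph{abelian} if it lies in the Tannakian subcategory generated by abelian varieties. One expects the following.

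\begin{conj}[see \cite{FFZ}]\label{conj}
If $b_2(X)>3$, then the whole motive $\mathfrak h(X)$ is abelian.
\end{conj}

This was proved for the deformation type $K3^{[n]}$ by Schlickewei \cite{Schl}, for the generalized Kummer and $\mathrm{OG}6$ types by Soldatenkov \cite{Sol}, and for $\mathrm{OG}10$ by Floccari, Fu and Zhang \cite{FFZ}. Each proof deforms $X$ to a moduli space of sheaves on a surface, and so requires knowing the deformation type. For arbitrary $X$, Tang--Zou and Ito--Zou \cite{TZ,IZ} recently proved the Mumford--Tate conjecture. That result compares two realizations of $\mathfrak h(X)$, but does not produce motivated cycles. Our main theorem requires no model for $X$.

\begin{thm}\label{main}
Let $X$ be a projective hyper-K\"ahler manifold. Assume that $H^2(X,\Q)$ contains an isotropic plane for the Beauville--Bogomolov--Fujiki form $q$. Then $\mathfrak h(X)$ is abelian.
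\end{thm}

By Meyer's theorem, the hypothesis holds whenever $b_2(X)\geq7$. We do not treat the remaining lattices, which have rank at most six; no manifold with such a lattice is known. Hodge classes on abelian motives are motivated \cite{And}, so we obtain:

\begin{cor}
On a product of abelian varieties and projective hyper-K\"ahler manifolds with $b_2\geq7$, every Hodge class is motivated. In particular, it is absolute Hodge.
\end{cor}

Here is an outline of the proof. The hyper-K\"ahler SYZ conjecture, proved in the recent preprints \cite{EM,OAI}, lets us assume that $X$ has a Lagrangian fibration $X\to B$. The decomposition theorem splits $\mathfrak h(X)$ into motives $M_Z$ indexed by subvarieties $Z\subset B$. Each is built from a symplectic abelian scheme over an open subset of $Z$ and a local system with finite monodromy (\S\ref{supports}). The cover of $Z$ trivializing this local system could be too ramified to carry a compact symplectic variety. In \S\ref{covers} we use a degeneration and the theory of complements to show that smaller covers suffice. This reduces Theorem \ref{main} to the case $Z=B$, at the price of allowing singularities.

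\begin{thm}\label{full}
Let $S$ be a projective primitive symplectic variety with $\Q$-factorial terminal singularities and $b_2(S)\geq5$. Assume that the real part of some symplectic form on $S$ has rational cohomology class. Then for any Lagrangian fibration $S\to B$ and any resolution $Y\to S$ that is an isomorphism over the smooth locus, the full-support motive $M_B(Y)$ is abelian.
\end{thm}

The proof occupies \S\S\ref{fullsec}--\ref{tropsec}, which do not depend on \S\S\ref{supports}--\ref{covers}. See \S\ref{overview} for a summary.

\section{Our setting}

All varieties are complex. Let $g\colon Y\to B$ be a morphism of projective varieties with $Y$ smooth. For $Z\subset B$ irreducible, let $\mc P^i_Z$ be the summand of ${}^p\mc H^i(Rg_*\Q)$ with strict support $Z$, and put
\[
M_Z(Y)=\bigoplus_i H^*(B,\mc P^i_Z).
\]

\begin{thm}[de Cataldo--Migliorini \cite{dCM}; see also \cite{Pat}]\label{dcm}
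The perverse filtration on $H^*(Y)$ and the decomposition of its graded pieces by supports are motivated. Thus the $M_Z(Y)$ are motives, and $\mathfrak h(Y)\cong\bigoplus_Z M_Z(Y)$.
\end{thm}

A cycle on $Y'\times_BY$ induces a map of direct images, and so a morphism $M_Z(Y')\to M_Z(Y)$ up to Tate twist. It is surjective if it is surjective on the local systems underlying the $\mc P^i_Z$. In particular, suppose that $S\to B$ is a fibration with smooth general fibre. Then $M_B$ is the same for all smooth projective models with that general fibre, and we denote it by $M_B(S)$.

We use symplectic varieties in the sense of Beauville, with the terminology of \cite{BL}. Such a variety is \emph{primitive} if $H^1(\mc O)=0$ and its reflexive two-form is unique up to scalar.

\begin{lemma}\label{product}
Let $S\to Z$ be a Lagrangian fibration of a projective symplectic variety. There is a Galois quasi-\'etale cover $S_0\times\dots\times S_k\to S$ whose map to $Z$ has as Stein factorization a product of Lagrangian fibrations $S_i\to Z_i$. Here $S_0$ and $Z_0$ are abelian varieties. For $i>0$, the variety $S_i$ is primitive symplectic, and $Z_i$ is a $\Q$-factorial klt Fano variety of Picard number one.
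\end{lemma}

\begin{proof}
By \cite{HP} there is a product cover with $S_i$ irreducible symplectic for $i>0$. To make it Galois, replace the factors by the general leaves of the induced foliations on a Galois closure; the deck group permutes these foliations. As $H^1(S_i,\mc O)=0$ for $i>0$, an ample class on $Z$ pulls back to a sum of semiample classes on the factors. The fibres of the resulting maps are isotropic, and hence Lagrangian by a dimension count. The assertions about $Z_i$ are in \cite[Theorem 3]{Schw}.
\end{proof}

By \cite{Sol}, the conclusion of Theorem \ref{main} depends only on the deformation class of $X$. We now choose a convenient member of that class.

\begin{lemma}\label{choice}
We may assume that $X$ is a very general member of an algebraic family of Lagrangian fibrations over a curve $\mc C$, with the following properties.
\begin{enumerate}
\item The transcendental part $T\subset H^2(X,\Q)$ has rank three, and $\mc C$ dominates a modular curve attached to $T$.
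\item The real part of the symplectic form $\sigma$ of $X$ has rational class.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a non-zero integral isotropic class $\ell$. On a very general deformation keeping it of type $(1,1)$, one of $\pm\ell$ is nef, and so defines a Lagrangian fibration \cite[Theorem 1.2]{EM}. The fibration persists in small deformations that keep $\ell$ of type $(1,1)$ \cite{Mat16}. These include projective ones, say with polarization $a$. We obtain an algebraic family of fibrations dominating an arithmetic quotient of the period domain of $\Lambda'=\langle\ell,a\rangle^\perp$.

By hypothesis $\Lambda'_\Q$ is isotropic, so it has a subspace $T$ of signature $(2,1)$ that represents zero. Moving $T$ by $\mathrm{SO}(\Lambda'_\Q)$, we arrange that its modular curve meets the interior of the period image. This gives $\mc C$. The periods whose real plane contains a given positive vector of $T$ form a geodesic, which contains very general points.
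\end{proof}

Here ``very general'' means that $X$ is a geometric generic fibre over a countable field of definition. Thus any algebraic construction on $X$ spreads out over a finite cover of an open subset of $\mc C$.

\section{The supports}\label{supports}

Let $f\colon X\to B$ be as in Lemma \ref{choice}, let $\dim X=2n$, and let $\eta$ be an integral K\"ahler form. Every component of every fibre $X_b$ is Lagrangian \cite{Mat00}.

\subsection{The abelian scheme attached to a support}
Proposition \ref{ngo} below is a form of Ng\^o's support theorem \cite{Ngo}, which de Cataldo, Kim and Schnell \cite{dCKS} have established for all Lagrangian fibrations. We give an argument because we need the particular description it provides.

Let $U$ be a small contractible Stein neighbourhood of $b\in B$, with $H^*(f^{-1}U)=H^*(X_b)$. For $\alpha,\beta\in H^1(X_b)$, let $\langle\alpha,\beta\rangle$ be the integral of $\alpha\beta\eta^{n-1}$ over a smooth fibre above $U$.

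\begin{lemma}\label{circles}
The radical of this pairing is $W_0H^1(X_b)$. The integral classes $\alpha$ define commuting circle actions on $f^{-1}U$ over $U$. The derivations $\iota_\alpha$ of degree $-1$ that they induce on cohomology satisfy $\iota_\alpha\beta=\pm\langle\alpha,\beta\rangle$.
\end{lemma}

\begin{proof}
The exponential sequence embeds $H^1(f^{-1}U,\Z)$ in $H^0(U,R^1f_*\mc O)$, and $R^1f_*\mc O$ is torsion-free by Koll\'ar's theorem. So $H^1(X_b)$ embeds in the limit mixed Hodge structure along a general curve through $b$. It lies in $W_1$. On $W_1$ the pairing kills $W_0$ and polarizes $\Gr^W_1$, which proves the first claim.

The current $f_*(\sigma\wedge\alpha\wedge\eta^{n-1})$ is closed and of type $(1,0)$, so it is a holomorphic form on $U^{\mathrm{reg}}$. Its pull-back corresponds under $\sigma$ to a vertical vector field, which extends to $f^{-1}U$ because $f$ is equidimensional. On a smooth fibre, the flow for unit time traces out the integral homology class dual to $\pm\alpha\eta^{n-1}$. The flows are therefore periodic and commute, first on smooth fibres and then everywhere. The formula for $\iota_\alpha\beta$ can be checked on a smooth fibre.
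\end{proof}

Let $Z\subset B$ be irreducible of dimension $r$, and put $\delta=n-r$. Let $Z^\circ$ be a sufficiently small dense Zariski open subset, and let $W=f^{-1}(Z^\circ)$. Choose a resolution $\wt W\to W$ that is smooth over $Z^\circ$. Put
\[
V=\Gr^W_1R^1f_*\Q|_{Z^\circ}.
\]
Thus $V_b$ is the image of $H^1(X_b)$ in $H^1(\wt W_b)$. For $\xi\in T_bZ^\circ$, contracting $\sigma_W=\sigma|_{\wt W}$ with local lifts of $\xi$ gives a holomorphic one-form $\theta(\xi)$ on $\wt W_b$.

\begin{lemma}\label{theta}
The map $\theta$ embeds $T_bZ^\circ$ in $V_b^{1,0}$. In particular $\dim V_b\geq2r$.
\end{lemma}

\begin{proof}
A vector that is $\sigma$-orthogonal to a Lagrangian fibre is tangent to it, so $\theta$ is injective. Transport a loop in $X_b$ to a nearby fibre over $Z^\circ$, and integrate $\sigma$ over the resulting cylinder. Since $\sigma$ vanishes on the fibres, this defines a germ of function on $Z^\circ$ with values in $H^1(X_b,\C)$. Its image in $H^1(\wt W_b,\C)$ has derivative $\theta$.
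\end{proof}

Suppose now that $Z$ is a support of $Rf_*\Q$. Let $\mc N$ be the graded local system on $Z^\circ$ formed by the summands with strict support $Z$. Its stalk is the image of $H^*_W(f^{-1}U)\to H^*(X_b)$. Hence $\mc N$ lies in degrees $[2\delta,2n]$, and $\mc L=\mc N^{2\delta}$ is spanned by the classes $[W_i]$ of the components of $W\cap f^{-1}U$. In particular the monodromy group $G$ of $\mc L$ is finite.

\begin{prop}\label{ngo}
We have $\dim V_b=2r$, and cup product gives an isomorphism $\bigwedge^\bullet V\otimes\mc L\cong\mc N$.
\end{prop}

\begin{proof}
The space $\mc N_b$ is stable under the $\iota_\alpha$ and under cup product with $H^1(X_b)$. Cup product with $W_0$ vanishes by purity. By Lemma \ref{circles}, these operators make $\mc N_b$ a module over the Clifford algebra of $V_b\oplus V_b^\vee$. So it is free over $\bigwedge^\bullet V_b$. Its degrees lie in an interval of length $2r$, while $\dim V_b\geq2r$. Therefore $\dim V_b=2r$, and all generators have degree $2\delta$.
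\end{proof}

From now on $Z$ denotes the normalization of the support. Let $A\to Z^\circ$ be an abelian scheme whose first cohomology is $V$. After a finite \'etale base change and further shrinking, each component $\wt W_i$ has a dominant map $\rho_i\colon\wt W_i\to A$ inducing $V\to H^1(\wt W_{i,b})$; here we use the lattice in $V$ coming from $H^1(X_b,\Z)$.

Restrict $\sigma_W$ to a multisection of one $\rho_i$, take the trace to $A$, and divide by the degree. The result is a two-form $\sigma_A$, regular on any smooth compactification $\bar A$. It vanishes on the fibres, and its contraction map is $\theta$. Hence it is symplectic on $A$, and $\rho_i^*\sigma_A^r=\sigma_W^r$ for all $i$. Its class is the image of $[\sigma]$ under an algebraic correspondence.

\begin{cor}\label{quotient}
Let $Z'\to Z$ be a finite normal cover, possibly disconnected, that is \'etale over $Z^\circ$. Suppose that its permutation local system surjects onto $\mc L$. Let $\bar A'\to Z'$ be a smooth projective model of the pull-back of $A$. Then $M_Z(X)$ is a quotient of $M_{Z'}(\bar A')(-\delta)$.
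\end{cor}

\begin{proof}
Pull-back by $\rho_i$, followed by the Gysin map to $X$, sends $\beta\in\bigwedge^\bullet V$ to $\beta\cup[W_i]$. Lift the given surjection to the permutation local systems of the covers over which the $\rho_i$ are defined. The lift is a rational combination of finite correspondences. Compose these correspondences, take closures, and apply Proposition \ref{ngo}.
\end{proof}

\subsection{Behaviour along a divisor}
Let $D\subset Z$ be a prime divisor, with equation $z$ near a general point. Define
\[
\vartheta_D=\sup\bigl\{c:\ |z|^{-2c}\,|\sigma_A^r|^2\text{ is integrable over a neighbourhood of that point}\bigr\}.
\]
The same definition applies on any finite cover of $Z$, where $\vartheta_D$ is multiplied by the ramification index. The next lemma exploits the isomorphism $\sigma^r\colon\Omega_X^\delta\to\Omega_X^{2n-\delta}$, whose role in the decomposition theorem is studied in \cite{Schn}.

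\begin{lemma}\label{angle}
If the local monodromy of $\mc L$ around $D$ has an eigenvalue of order $m\geq1$, then $m\vartheta_D\leq1$.
\end{lemma}

\begin{proof}
Compactify $\wt W$ smoothly over $Z$, with a map $\iota\colon\wt W\to X$, and work over a neighbourhood of a general point of $D$. Consider the locally constant matrix
\[
Q_{ji}=\int_{\wt W_{j,b}}[W_i]\,\eta^r .
\]
By relative hard Lefschetz, $Qc\neq0$ exactly when $\sum c_i[W_i]\neq0$ in $\mc L_\C$. Since $\mc L$ is rational, there is a flat eigenvector $c$ with $Qc\neq0$ such that $u=z^{-1/m}c$ is a single-valued meromorphic function on $\wt W$.

Suppose that $m\vartheta_D>1$. The fibres of each $\rho_i$ have constant volume for a K\"ahler metric on $\wt W$. So $u\sigma_W^r$ is square integrable, and hence holomorphic. Write the current $\iota_*(u\sigma_W^r)$ as $\sigma^r\wedge\zeta$, with $\zeta$ a $\bar\partial$-closed current of type $(\delta,\delta)$. Pull the Dolbeault class of $\zeta$ back to $\wt W$, multiply by $\eta^r$, and integrate along the connected components of the fibres. We get a holomorphic function on the Stein factorization of $\wt W\to Z$. Away from $D$ we have $\zeta=\iota_*u$, so this function is $z^{-1/m}Qc$. It has a pole, which is a contradiction.
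\end{proof}

In particular $\vartheta_D\leq1$. The inertia group at $D$ is trivial if $\vartheta_D>1/2$, and has order at most two if $\vartheta_D>1/3$. We next compactify by the minimal model program, as in \cite{Sac}.

\begin{lemma}\label{compactify}
Let $Z'\to Z$ be a connected finite normal cover, \'etale over $Z^\circ$, with $\vartheta_{D'}\leq1$ for all prime divisors $D'\subset Z'$. Then the pull-back of $A$ extends to a Lagrangian fibration $S'\to Z'$ of a projective symplectic variety.
\end{lemma}

\begin{proof}
The divisor of $\sigma_A^r$ on $\bar A'$ is effective and vertical. We show that it omits a prime divisor dominating any given $D'$.

Apply Lemmas \ref{circles} and \ref{theta} to the image of $D'$ in $B$. They show that the local monodromy of $V$ around $D'$ fixes a subspace of dimension at least $2r-2$. After a base change $z=x^m$, the abelian scheme acquires semi-abelian reduction. The group $\mu_m$ then has at most one non-trivial eigenvalue on the Lie algebra of the special fibre. So near the zero section there are coordinates $x,z_2,\dots,z_r,w_1,\dots,w_r$ in which $x$ has weight $1$, $w_1$ has weight $a\in[0,m)$, and the rest are invariant.

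A generator of the Hodge line bundle has norm bounded above and below by powers of $|\log|x||$. Therefore $\sigma_A^r$ is a unit times
\[
x^{m\vartheta_{D'}-1}\,dx\,dz_2\cdots dz_r\,dw_1\cdots dw_r .
\]
In the invariant chart with coordinates $z$ and $w_1/x^a$ in place of $x$ and $w_1$, its order along $z=0$ is $\vartheta_{D'}+a/m-1$. This is a non-negative integer less than one, so it is zero. That divisor appears on $\bar A'$, since exceptional divisors over a smooth variety have positive discrepancy.

Thus the canonical divisor is very exceptional over $Z'$, and a relative minimal model program contracts it \cite[Theorem 1.8]{Bir}. On the resulting terminal variety, $\sigma_A$ is non-degenerate at every smooth point.
\end{proof}

\section{The symplectic covers}\label{covers}

An inertia generator of order six could have eigenvalues of orders two and three only. So Lemma \ref{angle} does not allow us to apply Lemma \ref{compactify} to the Galois cover $\wt Z\to Z$ with group $G$. We will use the following instead.

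\begin{prop}\label{commute}
The inertia groups of all prime divisors of $\wt Z$ lying over divisors $D$ with $\vartheta_D\leq1/3$ generate an abelian subgroup of $G$.
\end{prop}

\subsection{Maximal degenerations}
Consider an algebraic family of klt Calabi--Yau pairs over a punctured curve germ. Extend it crepantly to a simple normal crossings model. Add a multiple of the special fibre so that the largest coefficient is one. The family is \emph{maximal} if the components of coefficient one have a zero-dimensional stratum.

Maximality is invariant under base change, crepant birational maps and finite crepant covers. A product is maximal exactly when its factors are. When there is no boundary, maximality means that the total volume of an algebraic volume form behaves like $|t|^a|\log|t||^{d}$, where $d$ is the fibre dimension \cite{BJ}.

\begin{lemma}\label{fano}
Let $(F,\Gamma)$ be a maximal family, and let $\Delta_0\leq\Gamma$ have coefficients in $\{1/2,2/3\}$.
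\begin{enumerate}
\item If $\Delta_0=\Gamma$, then no coefficient equals $2/3$.
\item Suppose that $-(K_F+\Delta_0)$ is ample. Let $\wt F\to F$ be a family of connected Galois covers, branched in codimension one only along $\Delta_0$, and with index at most two along the components of coefficient $1/2$. Then the inertia groups over the components of coefficient $2/3$ commute with one another.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The index-one cover has trivial canonical class and no boundary, and its Galois group acts faithfully on the volume form. By maximality, the limit of the line of volume forms maps isomorphically to the top weight quotient of the limit mixed Hodge structure. That quotient is a rational line. So the index is at most two, and $2\Gamma$ is integral.

(2) Since $\Gamma-\Delta_0$ is ample, the usual tie-breaking argument perturbs $\Gamma$ to a klt Calabi--Yau boundary $\Gamma'\geq\Delta_0$ whose degeneration has a unique log canonical place $E$. We can take $E$ to be one of the log canonical places for $\Gamma$. By \cite{BCHM} there is a model $\mc F$ of the family, with special fibre supported on $E$, on which $-(K_{\mc F}+\Delta_0+E)$ is relatively ample. The pair $(\mc F,\Delta_0+E)$ is plt because $(\mc F,\Gamma'+E)$ is.

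The different of $\Delta_0$ makes $E$ a klt log Fano pair with standard coefficients. The different of $\Gamma$ is a complement of coregularity zero, meaning that the minimal strata of a dlt modification are points. For such a pair, \cite[Theorem 4]{FFMP} provides a $2$-complement of coregularity zero. Complements lift from the reduced boundary of a relatively log Fano plt pair \cite[Proposition 6.2]{PS}. We obtain $\Gamma^+\geq\Delta_0+E$ such that $(\mc F,\Gamma^+)$ is log canonical of coregularity zero and $2(K_{\mc F}+\Gamma^+)\sim0$. The coefficients $2/3$ have now become $1$.

The crepant pull-back of $\Gamma^+$ to the normalization of $\mc F$ in $\wt F$ is therefore effective. Take an equivariant dlt modification of this pair. By \cite[Theorem 4.40]{Kol}, each stratum contains a zero-dimensional one. Moreover, any two zero-dimensional strata are joined by a chain of one-dimensional strata, each of which contains exactly two of them.

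Let $\gamma$ fix a boundary component of coefficient one pointwise. Then $\gamma$ fixes a zero-dimensional stratum and preserves each boundary branch through it. This property passes along each one-dimensional stratum of a chain, so it holds at every zero-dimensional stratum. At any one such point, all these elements $\gamma$ act diagonally on the tangent space. Since the stabilizer of a point acts faithfully on its tangent space, they commute.
\end{proof}

\begin{proof}[Proof of Proposition \ref{commute}]
Let $S\to Z$ be given by Lemma \ref{compactify}. Spread everything out, and work near a puncture of $\mc C$ above a cusp. The polynomial $x\mapsto\int_{\bar A}x^{2r}$ on $T$ is monodromy invariant, so it is a multiple of $q^r$. Hence the volume of $\sigma_A^r$ is proportional to $q(\sigma,\bar\sigma)^r$. This behaves like $|t|^a|\log|t||^{2r}$, so $S$ is maximal.

The discriminant of $S\to Z$ is $\Delta=\sum(1-\vartheta_D)D$. Apply the canonical bundle formula to the total spaces. The moduli part is semiample on a birational model \cite{Fuj}, and a general member gives a family of klt Calabi--Yau pairs $(Z,\Gamma)$ with $\Gamma\geq\Delta$. By the definition of the discriminant, log canonical places upstairs restrict to log canonical places downstairs. A valuation of rational rank $2r+1$ restricts to one of rational rank at least $r+1$. So $(Z,\Gamma)$ is maximal.

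Put
\[
\Delta_0=\tfrac12\sum_{1/3<\vartheta_D\leq1/2}D+\tfrac23\sum_{\vartheta_D\leq1/3}D\ \leq\ \Delta .
\]
We separate the directions in which $\Gamma-\Delta_0$ is ample from those in which it is trivial. By Lemma \ref{product}, $Z=\widehat Z/H$ with $\widehat Z=Z_0\times\dots\times Z_k$. The pull-back of $\Gamma-\Delta_0$ is numerically a sum of a nef class on $Z_0$ and of ample or trivial classes on the other $Z_i$. Choose an $H$-stable complement, up to isogeny, to the null subvariety in $Z_0$. We obtain an equivariant \'etale map $\widehat Z\to Q\times Q'$, whose two projections have connected fibres, such that the class is pulled back from an ample class on $Q'$.

Let $F$ and $F'$ be general fibres of $Z\to Q/H$ and $Z\to Q'/H$. Then $-(K_F+\Delta_0|_F)$ is ample, and $\Gamma|_{F'}=\Delta_0|_{F'}$. The crepant pull-back of $\Delta$ to $\widehat Z$ is the sum of the discriminants of the $S_i\to Z_i$, and $\Gamma-\Delta$ is pulled back from $Q'$. So the crepant pull-back of $(Z,\Gamma)$ is \'etale over a product of Calabi--Yau pairs on $Q$ and $Q'$. It follows that $(F,\Gamma|_F)$ and $(F',\Gamma|_{F'})$ are both maximal.

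By Lemma \ref{fano}(1), the divisors with $\vartheta_D\leq1/3$ miss $F'$. They are therefore pulled back from $Q'/H$, and they dominate $Q/H$. Fix a connected component $\wt F$ of the preimage of $F$ in $\wt Z$. Every prime divisor of $\wt Z$ above one of them meets $\wt F$ in a divisor, with the same inertia group. Now apply Lemma \ref{fano}(2).
\end{proof}

\subsection{Proof of Theorem \ref{main}, assuming Theorem \ref{full}}
By Theorem \ref{dcm} it suffices to treat one $M_Z(X)$. If $r=0$ it is spanned by algebraic classes, so assume $r>0$.

Choose a basis of $\mc L_\C$ consisting of eigenvectors $v$ for the abelian group of Proposition \ref{commute}. Let $Z_v$ be the quotient of $\wt Z$ by the stabilizer of $v$. Each ramification index $m$ of $Z_v$ over a divisor $D$ is the length of the orbit of $v$ under an inertia group. If $\vartheta_D\leq1/3$, then $m$ is the order of an eigenvalue. Otherwise $m\leq2$, and $m=2$ forces $\vartheta_D\leq1/2$. In all cases $m\vartheta_D\leq1$, by Lemma \ref{angle}.

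Lemma \ref{compactify} now gives symplectic varieties $S_v\to Z_v$. By Corollary \ref{quotient}, it suffices to show that each $M_{Z_v}(S_v)$ is abelian. Apply Lemma \ref{product} to $S_v$. Our motive is a quotient of $\mathfrak h(S_0)\otimes\bigotimes_{i>0}M_{Z_i}(S_i)$.

For $i>0$, the symplectic class of $S_i$ is the image of $[\sigma]$ under a morphism of rational Hodge structures. So its real part is rational, and the irreducible Hodge structure $T$ embeds in $H^2(S_i)$. As $S_i$ is projective and fibred, it has Picard number at least two. Hence $b_2(S_i)\geq5$, and Theorem \ref{full} applies to a $\Q$-factorial terminalization of $S_i$. \qed

\section{The full-support motive is abelian}\label{fullsec}

\subsection{Overview}\label{overview}
We change notation. Let $f\colon S\to B\subset\PP^N$ be as in Theorem \ref{full}, let $d=\dim S$, and let $\Lambda=H^2(S,\Z)/\text{torsion}$. The general fibre of $f$ is an abelian variety contained in the smooth locus \cite{Schw}. Let $(S_u)_{u\in\Def}$ be the locally trivial Kuranishi family. The functorial resolutions $Y_u$ form a smooth family, which we identify differentiably with $Y\times\Def$, where $Y=Y_0$.

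We use the following results of Bakker and Lehn \cite[Theorems 1.1 and 1.2, \S\S6 and 8]{BL}.
\begin{itemize}
\item On a component of the marked moduli space, the period map is a surjective local isomorphism. It is bijective over very general periods, and its fibres consist of bimeromorphic varieties. All members are $\Q$-factorial and terminal.
\item The monodromy group has finite index in $\mathrm O(\Lambda)$.
\item A member with a rational $(1,1)$-class of positive square is projective.
\item Each polarized member lies in a locally trivial projective family over a smooth variety, with \'etale period map. We call this a \emph{polarized family}.
\end{itemize}

On any Andr\'e motive, let $e$ be the projector onto the sum of its non-abelian simple summands. We must show that $e$ vanishes on $M_B(Y)$. We first prove that $e$ is constant under deformation. We then prove that, in a degeneration, $e$ acts locally on the dual complex of the special fibre.

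The link with $f$ is that some small deformations of $S$ lie far out in a cusp of a fixed polarized family. This phenomenon underlies Verbitsky's ergodicity theorem \cite{Ver}. The picture of Gross--Wilson and Kontsevich--Soibelman \cite{GW,KS} predicts that $f$ then factors approximately through a dual complex. We prove this in \S\ref{tropsec}. It follows that $e$ acts locally on $B$, and it must vanish where the fibres are tori.

\subsection{Deformation invariance}

\begin{lemma}\label{monodromy}
Let $\Pi\subset\mathrm{GL}(H^*(Y))$ be the group of monodromy operators of locally trivial families. On a subgroup of finite index, its action comes from an algebraic representation of $\Spin(\Lambda_\Q)$.
\end{lemma}

\begin{proof}
The group $\Spin(\Lambda_\Q)$ is almost simple of real rank at least two. By Margulis superrigidity \cite{Mar}, it suffices to show that $\Pi\to\mathrm O(\Lambda)$ has finite kernel.

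Take two marked Kuranishi families, possibly equal, over a ball $U$ in the period domain. By local Torelli, the space of marked isomorphisms between their fibres is \'etale over $U$. Over a very general point it is non-empty. It is also proper there: the graphs have bounded volume, a limit of graphs gives a bimeromorphic map, and at a very general point such a map is an isomorphism \cite[\S6]{BL}.

So it is a finite covering of the connected, dense set of very general points of $U$. The marked isomorphisms therefore induce a finite set of isomorphisms between the two constant local systems $H^*(Y_u)$, and this set is independent of the very general point. Thus these local systems glue over the period domain, up to the action of a finite group. The period domain is simply connected, so the kernel is contained in that finite group.
\end{proof}

Let $\mc S\to\mc T$ be a polarized family, with resolution $\mc Y$. After a finite \'etale base change there is a Kuga--Satake abelian scheme \cite{Del}. Its first cohomology is a faithful representation of the spin group of the primitive lattice. By Lemma \ref{monodromy}, for some power $\mc A$ of it, the local system $H^*(Y_t)$ is a quotient of a sum of copies of $H^*(A_t)$. Let $\mc W$ be a smooth compactification of $\mc Y\times_{\mc T}\mc A$. By the theorem of the fixed part, the action of correspondences gives a flat surjection
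\begin{equation}\label{ev}
H^*(\mc W)\otimes H^*(A_t)\longrightarrow H^*(Y_t).
\end{equation}
Up to Tate twists it is a morphism of motives, so it intertwines $e\otimes1$ with $e$. Hence \emph{$e$ is flat in polarized families}.

To compare different polarizations we use the following construction. Cover the Kuranishi family by finitely many product charts, each embedded in an affine space. Smoothness and norms on $S_u$ will refer to these embeddings. A morphism $g\colon S\to\PP^M$ extends trivially over each chart. Glue the extensions by a partition of unity and a smooth retraction onto $\PP^M$. We obtain smooth maps $g_u\colon S_u\to\PP^M$ that differ from $g$, in each chart and each $C^k$-norm, by $O(|u|)$.

Take $g$ to be an embedding. Each real class near the hyperplane class is represented, on a neighbourhood of $g(S)$, by a closed form near the Fubini--Study form. So there is an open cone $\mc V\subset\Lambda_\R$, containing an ample class, with the following property after shrinking $\Def$. Every $\kappa\in\mc V$ is represented on $S_u$ by a closed two-form $\kappa_u$ satisfying
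\begin{equation}\label{tame}
\kappa_u(v,Jv)\asymp|v|^2\quad\text{uniformly in }u.
\end{equation}

\begin{lemma}\label{flat}
If $u$ is small and $S_u$ is projective, then the projectors $e$ of $Y_u$ and of $Y$ coincide.
\end{lemma}

\begin{proof}
Let $a\in\mc V$ be rational. At each point of the hypersurface $a^\perp\subset\Def$, the variety is projective, and $a$ is ample by \eqref{tame} and Kleiman's criterion. So $e$ is locally constant on $a^\perp$.

Choose non-proportional classes $a_0,a_1\in\mc V$ that are ample on $S$. If $a$ is close to $a_0$, then $a^\perp$ is $C^1$-close to $a_0^\perp$, and it meets $a_1^\perp$ near the origin. Hence $e$ takes its value at the origin on all of $a^\perp$ near the origin.

Now let $b$ be ample on $S_u$. Choose a real $(1,1)$-class on $S_u$ that is close to $a_0$ and not proportional to $b$. Rational approximations $a$ to it give points of $a^\perp\cap b^\perp$ converging to $u$. Since $e$ is constant on $b^\perp$ near $u$, the lemma follows.
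\end{proof}

\subsection{Locality}
Andr\'e motives are the semisimple Nori motives \cite{Ara}. Choose a Levi subgroup of Nori's motivic Galois group. This extends $e$ to an endomorphism of the Betti realization of every Nori motive, natural for morphisms. So $e$ also acts on the realization of any diagram in the derived category of Nori motives. It vanishes on objects whose simple subquotients are abelian. We use the six operations and nearby cycles for these motives, and their compatibility with Betti realization \cite{Ayo,IM,Tub}.

\begin{defn}
An open cover of a fibre $Y_t$ is \emph{adapted} if there are a finite topological space $P$, a continuous map $\pi\colon Y_t\to P$, and an endomorphism of $R\pi_*\Q$ such that:
\begin{enumerate}
\item[(a)] the endomorphism induces $e$ on $H^*(Y_t)$;
\item[(b)] for $U\subset P$ open, it kills the subalgebra of $H^*(\pi^{-1}U)$ generated by $H^1$;
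\item[(c)] the preimage of the smallest open neighbourhood of any point of $P$ is connected, and lies in a member of the cover.
\end{enumerate}
\end{defn}

\begin{defn}
A sequence of functions $\Psi_L$ on $\PP^d$, indexed by integers $L\to\infty$, is \emph{tropical} if it is uniformly bounded and
\[
\Psi_L=\frac aL\log\frac{\sum_i|P_{i,L}|^2}{\sum_i|Q_{i,L}|^2}.
\]
Here $(P_{i,L})_i$ and $(Q_{i,L})_i$ are bases of the space of forms of some degree. Both that degree and $a\in\Q$ are independent of $L$. A sequence of vector-valued functions is tropical if its components are.
\end{defn}

\begin{prop}\label{local}
Let $\mc S\to\mc T$ be a polarized family, let $p\colon\mc S\to\PP^d$ be a morphism, and let $t_L\in\mc T$. Let $\Psi_L\colon\PP^d\to[-R,R]^k$ be tropical, with $R$ rational. Cover $[-R,R]^k$ by finitely many open rational cubes. Then for infinitely many $L$, their preimages under $\Psi_L\circ p$ form an adapted cover of $Y_{t_L}$.
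\end{prop}

\begin{proof}
Regard $\rho=e^{-L}$, the point $t$ and the coefficients of the forms as parameters. The condition $|\Psi|\leq R$ and the preimages of the cubes are semialgebraic in these parameters. By Hardt's triviality theorem and the flatness of $e$, the parameter set is a finite union of connected semialgebraic pieces, on each of which adaptedness is constant. Some piece contains infinitely many of our parameters. It therefore contains a semialgebraic arc along which $\rho\to0$. Complexifying the arc, we may assume that $t$ and the coefficients are rational functions on an algebraic curve with local parameter $w$, and that $\rho=w^m$. We must prove adaptedness for small $w>0$.

Take a projective semistable model on which the maps $[P_i]$ and $[Q_i]$ are morphisms. Write its special fibre as $\bigcup D_j$, with $D_j=\{s_j=0\}$. Up to an error tending to zero with $w$, the function $\Psi$ is an affine function of the barycentric coordinates $\log\|s_j\|/\log w$ on each simplex of the dual complex. After a further base change and semistable subdivision, its oscillation on each simplex is as small as we wish.

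Let $P$ be the set of non-empty $I$ with $\bigcap_{j\in I}D_j\neq\emptyset$. Its open subsets are those closed under passing to smaller $I$. Fix a small $\eps>0$, and for $w\ll\eps$ put
\[
\pi(y)=\{j:\|s_j(y)\|\leq\eps\}.
\]
An open set $U\subset P$ determines a Zariski open union $Y_U$ of strata of the special fibre. Compatibly with restriction, we have
\[
R\Gamma(\pi^{-1}U,\Q)=R\Gamma(Y_U,R\psi\Q).
\]
The right-hand side is a diagram of Nori motives, so $e$ acts on $R\pi_*\Q$. If $U$ is the smallest neighbourhood of $I$, then $Y_U$ is connected. This proves (c).

The kernel of the restriction of $H^1(Y_U,R\psi\Q)$ to the stalks is $H^1(Y_U)$, and the stalks are the cohomology of tori. So this group has abelian subquotients, which proves (b). The same argument applies to the limit cohomology of $\mc A$, which is generated by $H^1$. Taking nearby cycles in \eqref{ev} then shows that $e$ on the limit of $H^*(Y_t)$ is induced by $e\otimes1$. This proves (a).
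\end{proof}

\subsection{Proof of Theorem \ref{full}}
The following proposition is proved in \S\ref{tropsec}. For a finite map $p$, we write $p_*$ for summation over the fibres, with multiplicities.

\begin{prop}\label{trop}
There exist a polarized family $\mc S\to\mc T$, a fibrewise finite morphism $p\colon\mc S\to\PP^d$, points $u_L\to0$ in $\Def$, and isomorphisms $S_{u_L}\cong S_{t_L}$ with $t_L\in\mc T$, having the following property. Put $f_L=f_{u_L}$. For every smooth function $\chi$ on $\PP^N$ and every $\eps>0$, there is a tropical sequence such that
\[
|p_*(\chi\circ f_L)-\Psi_L|<\eps\quad\text{on }\PP^d,\text{ for all large }L.
\]
\end{prop}

Fix a small $\eps>0$, and let $m=\deg p$. By compactness of $\mathrm{Sym}^m\PP^N$, approximate values of finitely many sums $\sum_i\chi(x_i)$ determine a multiset $\{x_1,\dots,x_m\}$ to any prescribed accuracy. Apply Proposition \ref{trop} to these functions $\chi$, and Proposition \ref{local} to small cubes. The preimage of a cube is then mapped by $f_L$ into a union of $m$ small balls, so a connected subset of it has small image. Moreover $f_L\to f$ uniformly on $Y$. Using Lemma \ref{flat}, we obtain $\pi\colon Y\to P$ satisfying (a) and (b), such that $f$ maps each set in (c) to a set of diameter less than $\eps$.

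Let $\mc K=Rf_*\Q_Y$, viewed on $\PP^N$. For $O\subset\PP^N$ open, let $O^\eps$ be its $\eps$-neighbourhood, and let $U(O)$ be the smallest open set containing $\pi(f^{-1}O)$. Then
\[
f^{-1}O\subset\pi^{-1}U(O)\subset f^{-1}O^\eps .
\]
Applying $e$ in the middle gives a map of presheaves of complexes $R\Gamma(O^\eps,\mc K)\to R\Gamma(O,\mc K)$.

Let $N_\eps$ be the closed $\eps$-neighbourhood of the diagonal, with projections $p_1,p_2$. Comparing stalks shows that the source sheafifies to $\mc K^\eps=Rp_{1*}p_2^*\mc K$. By adjunction,
\[
\Hom(\mc K^\eps,\mc K)=H^0_{N_\eps}\bigl(\PP^N\times\PP^N,\ R\mc{H}om(\mathrm{pr}_2^*\mc K,\mathrm{pr}_1^!\mc K)\bigr).
\]
By constructibility, for small $\eps$ this equals the same group with supports in the diagonal, which is $\Hom(\mc K,\mc K)$. Our map therefore factors as $\mc K^\eps\to\mc K\xrightarrow{\tilde e}\mc K$. By (a), $\tilde e$ induces $e$ on $H^*(Y)$.

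Choose in advance a contractible open subset of $B$ over which $f$ is a torus bundle, and a point $b$ in it. The cohomology of its preimage is generated by $H^1$. For small $\eps$, property (b) shows that $\tilde e$ vanishes on $H^*(Y_b)$. Hence $\tilde e$ vanishes on each $\mc P^i_B$, and so $e$ vanishes on $M_B(Y)$. \qed

\section{Tropical approximation}\label{tropsec}

It remains to prove Proposition \ref{trop}. The letters $C$ and $c$ denote positive constants independent of $L$, which may change from line to line.

\subsection{A sequence of deformations}
Write $[\sigma]=h+i\lambda$, scaled so that $h\in\Lambda$. Let $\ell=f^*c_1(\mc O(1))$, which is isotropic. Choose a very general class $\kappa\in\mc V\cap H^{1,1}(S,\R)$ with $q(\kappa,\ell)=q(h)$. Let $\kappa^0$ be the isotropic vector in $\kappa+\R\ell$, and put
\[
\sigma_L=\sigma+\kappa^0/L,\qquad h_L=L\ell-h .
\]
Then $q(\sigma_L)=0$, $q(\sigma_L,h_L)=0$ and $q(h_L)=q(h)$. By local Torelli, $\sigma_L$ is the period of some $S_L=S_{u_L}$, with $|u_L|=O(1/L)$.

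A rational class orthogonal to $\sigma_L$ remains so as $\kappa$ varies. The differences of the vectors $\kappa^0$ span $\ell^\perp\cap H^{1,1}$. So such a class lies in $\langle h,\ell\rangle$, and is a multiple of $h_L$. Thus $S_L$ is projective of Picard number one. The class $h_L$ is ample, because it pairs positively with nearby K\"ahler classes.

Put $a=-Lh/q(h)$. If $L$ is sufficiently divisible, the Eichler transvection
\[
x\longmapsto x+q(x,\ell)a-q(x,a)\ell-\tfrac12q(a)q(x,\ell)\ell
\]
is a monodromy operator. It sends $h_L$ to $-h$, and $L\sigma_L$ to
\[
z_L=\kappa^0+iL\lambda+\tfrac12L^2\ell .
\]

Choose a polarized family for the component of the period domain of $h^\perp$ containing these points. This choice is independent of $\kappa$. After shrinking and passing to a neat level, its base $\mc T$ is affine, and is finite over the locus $\{\Phi\neq0\}$ in the Baily--Borel compactification, for some cusp form $\Phi$. We may also assume that sections of a $k$-th power of the polarization define a fibrewise finite map $p\colon\mc S\to\PP^d$.

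Expand $\Phi$ in a Fourier series at the cusp $\ell$. The leading term of $\Phi(z_L)$ is $e^{-cL}$ times a non-zero trigonometric polynomial in $\kappa$. Since $\kappa$ is very general, $|\Phi(z_L)|\geq e^{-CL}$ for large $L$. So $z_L$ lifts to a point $t_L\in\mc T$, and in an affine embedding of $\mc T$ we have
\begin{equation}\label{depth}
\|t_L\|\leq e^{CL}.
\end{equation}
By global Torelli, $S_{t_L}$ and $S_L$ are birational. They are $\Q$-factorial minimal models of Picard number one, so they are isomorphic. Under this isomorphism $p^*\mc O(1)$ has class $kh_L$.

\subsection{Energy estimates}
Write $Y_L=Y_{u_L}$. Let $\omega$ be the Fubini--Study form of $\PP^d$. Let $\eta_L$ be the pull-back by $f_L$ of the Fubini--Study form of $\PP^N$, and let $\kappa_L=\kappa_{u_L}$ be as in \eqref{tame}. Since $\bar\partial f_L=O(1/L)$, the closed form $\Theta=\eta_L+CL^{-2}\kappa_L$ satisfies
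\[
|df_L(v)|^2+|df_L(Jv)|^2\leq C\,\Theta(v,Jv)
\]
for a suitable $C$. By the Fujiki relation, $\int x\,h_L^{d-1}$ is a fixed multiple of $q(x,h_L)$ for $x\in\Lambda_\R$. The exceptional divisors of $Y_L$ pair to zero with $h_L^{d-1}$. Therefore
\begin{equation}\label{degrees}
\int\Theta\,h_L^{d-1}=O(1/L),\qquad\int\kappa_L\,h_L^{d-1}=O(L),\qquad\int\kappa_Y\,h_L^{d-1}=O(L).
\end{equation}
Here $\kappa_Y$ is a fixed K\"ahler form on $Y$, whose class is an ample class of $S$ minus an exceptional divisor. For large $L$ it is uniformly positive on the complex tangent lines of $Y_L$.

For a suitable $L'=L+O(1/L)$, the closed form
\[
\theta=L'\eta_L+\kappa_L/L-\operatorname{Re}\sigma_L
\]
has class $h_L$. Its $(0,2)$-part on $Y_L$ is bounded in every $C^j$-norm. Hodge theory in the compact family of the $Y_u$ gives a real one-form $\gamma$, bounded in $C^1$, such that $\theta-d\gamma$ has type $(1,1)$. Define $\varphi$ by
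\[
p^*\omega/k=\theta-d\gamma+dd^c\varphi,\qquad\sup\varphi=0 .
\]

Consider a line in $\PP^d$ that is transverse to the branch hypersurface and misses the image of the singular locus. Its preimage $\Sigma$ is a smooth connected curve, on which
\begin{equation}\label{oncurve}
dd^c\varphi=\mathfrak m+d\gamma,\qquad\mathfrak m=p^*\omega/k-L'\eta_L-\kappa_L/L .
\end{equation}
By \eqref{degrees}, the measure $\mathfrak m$ has total variation $O(1)$, and $\|\gamma\|^2_{L^2(\Sigma)}=O(L)$. The map $f_L|_\Sigma$ has Dirichlet energy $O(1/L)$.

\begin{lemma}\label{potential}
We have $\int_{Y_L}|\varphi|\,(p^*\omega)^d\leq CL$.
\end{lemma}

\begin{proof}
Let $\mu$ be the probability measure proportional to $|\sigma_L^{d/2}|^2$. Its density is bounded on $Y$, and $\varphi/L$ is uniformly quasi-plurisubharmonic. So $E=\{\varphi\geq-C_1L\}$ satisfies $\mu(E)\geq1/2$ for some $C_1$.

We use two consequences of \eqref{depth}, the \L ojasiewicz inequality and the volume bound for tubes around algebraic sets \cite{YC}. First, $\vol p(E)\geq e^{-CL}$. Indeed, in a projective embedding of $\mc Y$, the density of $\mu$ is at most $e^{CL}$, and the set where the Jacobian of $p$ is less than $\delta$ has volume at most $e^{CL}\delta^c$. Second, the lines on which two branch points are closer than $\delta$ have measure at most $e^{CL}\delta^c$.

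For $A\geq2C_1$, let $E'=\{\varphi\leq-AL\}$, and suppose that $v=\vol p(E')$ is positive. Choosing a random line and two random points on it gives a measure on $\PP^d\times\PP^d$ with density bounded below. So, for $\delta=(ve^{-L})^C$, there is a line whose branch points are $\delta$-separated, and whose preimage $\Sigma$ meets each of $E$ and $E'$ in area at least $\delta$.

On $\Sigma$ put $w=\min(\max(\varphi+AL,0),AL/2)$. By \eqref{oncurve},
\[
\|dw\|^2=-c\int_\Sigma w\,dd^c\varphi\leq CAL+C\sqrt L\,\|dw\|,
\]
so $\|dw\|^2\leq CAL$.

Divide the metric of the line by the maximum of $\delta$ and the distance to the branch points, and pull it back to $\Sigma$. The total area is $O(\log1/\delta)$. Balls of a fixed radius are uniformly bi-Lipschitz to balls in flat cones of bounded angle. As $\Sigma$ is connected, a set of area $s$, at most half the total, has perimeter at least $c\min(1,\sqrt s)$. The coarea formula and Cauchy--Schwarz give
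\[
(AL/2)^2\leq C\|dw\|^2\int_{c\delta}^{C\log1/\delta}\frac{ds}{\min(1,s)}\leq CAL\log(1/\delta).
\]
Thus $v\leq e^{-(cA-C)L}$. Integrating in $A$ proves the lemma.
\end{proof}

Fix $\chi$, and put $\psi=p_*(\chi\circ f_L)$. This is a continuous function on $\PP^d$, bounded uniformly in $L$.

\begin{lemma}\label{mean}
Let $R\geq1$. The value of $\psi$ at any point differs by at most $C/R+C/L$ from its mean over any sphere of radius at most $e^{-RL}$ about that point. Here $C$ is independent of $R$.
\end{lemma}

\begin{proof}
By continuity we may take the point $x$ to be general. On a general line through $x$, choose a standard affine coordinate $z$ centred at $x$. Let $D_\tau\subset\Sigma$ be the preimage of $\{|z|\leq e^{-\tau}\}$, let $c_\tau$ be its boundary, and put
\[
a(\tau)=\frac1L\int_{D_\tau}\kappa_L .
\]
We use two elementary inequalities. For a one-form $\alpha$ and a union of loops $c$,
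\[
\Bigl|\int_c\alpha\Bigr|\leq C\|\alpha\|_{C^1}\len(c)^2 .
\]
This follows by coning off the short loops in a chart. Next, for any map from $\Sigma$, the integral over $\tau\geq\tau_0$ of the squared length of the image of $c_\tau$ is at most $C$ times the energy of the map on $D_{\tau_0}$.

Write $d^c(\chi\circ f_L)=f_L^*d^c\chi+\alpha/L$, where $\alpha$ is bounded in $C^1$ on $S_L$. Let $m(\tau)$ be the mean of $\psi$ on the circle $|z|=e^{-\tau}$. Its derivative is proportional to $\int_{c_\tau}d^c(\chi\circ f_L)$. The two inequalities and \eqref{tame} give
\begin{equation}\label{osc}
|\psi(x)-m(\tau)|\leq C/L+Ca(\tau).
\end{equation}

To bound $a$, note first that $|\int_{D_\tau}\eta_L|\leq C\len(f_Lc_\tau)^2$. This is clear if the length is bounded below. Otherwise, cone off the loops in $\PP^N$. The resulting cycle has integral degree of absolute value less than one, so its degree is zero.

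Now integrate \eqref{oncurve} over $D_\tau$, and then over $\tau_0\leq\tau\leq RL$, where $\tau_0\in[0,1]$. The terms $p^*\omega$ and $L'\eta_L$ contribute $O(1)$, and $d\gamma$ contributes $O(L)$. Let $M(\tau)\leq0$ be the circular mean of $p_*\varphi$. Since $a$ is decreasing, we obtain
\[
(RL-1)\,a(RL)\leq CL+c\bigl(M(RL)-M(\tau_0)\bigr)\leq CL+c\,|M(\tau_0)| .
\]
Average over $\tau_0$ and over the lines through $x$. The last term becomes the integral of $|p_*\varphi|$ against a bounded density, which is $O(L)$ by Lemma \ref{potential}. So the average of $a(RL)$ is at most $C/R$. Averaging \eqref{osc} finishes the proof.
\end{proof}

\subsection{Approximation by plurisubharmonic functions}
The first bound in \eqref{degrees} is an estimate of the kind defining the complex Sobolev space of Dinh and Sibony \cite{DS}. By duality it yields a uniform approximation.

\begin{lemma}\label{hb}
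For each $\eps>0$ there is an integer $A$, independent of $L$, such that $|\psi-\frac AL(u-v)|\leq2\eps$ for some smooth $\omega$-plurisubharmonic functions $u$ and $v$ on $\PP^d$.
\end{lemma}

\begin{proof}
The functions $\frac AL(u-v)$ form a convex set containing the constants. If the assertion fails, the Hahn--Banach theorem gives probability measures $\mu$ and $\nu$ with
\begin{equation}\label{sep}
\int\psi\,d(\mu-\nu)>2\eps+\frac AL\sup_{u,v}\int(u-v)\,d(\mu-\nu).
\end{equation}
Convolution over the unitary group does not increase the supremum. So we may assume that $\mu$ and $\nu$ are smooth and positive. By Yau's theorem, $\mu=\omega_v^d$ and $\nu=\omega_u^d$ for some $u$ and $v$, where $\omega_u=\omega+dd^cu$. Put $\Xi=\sum_i\omega_u^i\wedge\omega_v^{d-1-i}$ and
\[
I=\int(u-v)\,d(\mu-\nu)=\int d(u-v)\wedge d^c(u-v)\wedge\Xi .
\]
Pull back to $Y_L$, integrate by parts and apply Cauchy--Schwarz. This gives
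\[
\int\psi\,d(\mu-\nu)\leq C\Bigl(I\int\Theta\wedge p^*\Xi\Bigr)^{1/2}\leq C\sqrt{I/L}\leq\eps+\frac{C}{\eps L}\,I .
\]
The middle step uses \eqref{degrees} and the fact that $\Theta$ and $\Xi$ are closed. For $A\geq C/\eps$ this contradicts \eqref{sep}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trop}]
Take $u$ and $v$ as in Lemma \ref{hb}. Convolve them with a smooth conjugation-invariant probability measure on the unitary group, supported within $ce^{-RL}$ of the identity and with derivatives of size at most $e^{CRL}$. They remain $\omega$-plurisubharmonic. Their gradients are now at most $e^{CRL}$, by the uniform $L^1$ bound for normalized $\omega$-plurisubharmonic functions. By Lemma \ref{mean},
\[
\bigl|\psi-\tfrac AL(u-v)\bigr|\leq2\eps+C/R+C/L .
\]

Let $(P_i)$ be an orthonormal basis of the forms of degree $j+j_0$ for the weight $e^{-2ju}$, where $j_0$ is a large constant depending only on $d$. Demailly's approximation theorem \cite{Dem} states that, for small $\delta$,
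\[
u(x)-\frac Cj\leq\frac1{2j}\log\sum_i\|P_i(x)\|^2\leq\sup_{B(x,\delta)}u+C\delta+\frac Cj\log\frac1\delta .
\]
Take $\delta=e^{-CRL}$, and define $(Q_i)$ in the same way from $v$. Then
\[
\Bigl|\psi-\frac A{2jL}\log\frac{\sum_i|P_i|^2}{\sum_i|Q_i|^2}\Bigr|\leq2\eps+\frac CR+\frac{CAR}j+\frac{CA}L .
\]
Choose first $R$ and then $j$ large, both independent of $L$. The resulting sequence is tropical, and it approximates $\psi$ to within $3\eps$ for large $L$.
\end{proof}

\begin{rmk}
\begin{enumerate}
\item This completes the proofs of Theorems \ref{full} and \ref{main}. In the language of \cite{FFZ}, the defect group of $X$ is trivial.
\item The isotropic plane in Theorem \ref{main} has two uses. It forces $b_2\geq5$, and it provides the cusp used in Proposition \ref{commute}. So for $b_2=5$ or $6$, the missing ingredient is a substitute for that proposition.
\item Let $X$ be as in Theorem \ref{main}, defined over a finitely generated subfield of $\C$. Combining the theorem with \cite{IZ}, every $\ell$-adic Tate class on a power of $X$ is a linear combination of motivated classes.
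\end{enumerate}
\end{rmk}

\begin{thebibliography}{BCHM}
\bibitem[An1]{AndHK} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. 305 (1996).
\bibitem[An2]{And} Y. Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES 83 (1996).
\bibitem[Ar]{Ara} D. Arapura, \emph{An abelian category of motivic sheaves}, Adv. Math. 233 (2013).
\bibitem[Ay]{Ayo} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[BL]{BL} B. Bakker and C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. 790 (2022).
\bibitem[Bi]{Bir} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
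\bibitem[BJ]{BJ} S. Boucksom and M. Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).
\bibitem[dCKS]{dCKS} M. A. de Cataldo, Y.-J. Kim and C. Schnell, \emph{Meromorphic group actions and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.
\bibitem[dCM]{dCM} M. A. de Cataldo and L. Migliorini, \emph{The projectors of the decomposition theorem are motivated}, Math. Res. Lett. 22 (2015).
\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil pour les surfaces $K3$}, Invent. Math. 15 (1972).
\bibitem[Dem]{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem[DS]{DS} T.-C. Dinh and N. Sibony, \emph{Decay of correlations and the central limit theorem for meromorphic maps}, Comm. Pure Appl. Math. 59 (2006).
\bibitem[EM]{EM} P. Engel and M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
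\bibitem[FFMP]{FFMP} F. Figueroa, S. Filipazzi, J. Moraga and J. Peng, \emph{Complements and coregularity of Fano varieties}, arXiv:2211.09187.
\bibitem[FFZ]{FFZ} S. Floccari, L. Fu and Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, Commun. Contemp. Math. 23 (2021).
\bibitem[Fu]{Fuj} O. Fujino, \emph{A canonical bundle formula for certain algebraic fiber spaces and its applications}, Nagoya Math. J. 172 (2003).
\bibitem[GW]{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of $K3$ surfaces}, J. Differential Geom. 55 (2000).
\bibitem[HP]{HP} A. H\"oring and T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. 216 (2019).
\bibitem[IZ]{IZ} K. Ito and H. Zou, \emph{Semisimplicity, purity and Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2610.07890.
\bibitem[IM]{IM} F. Ivorra and S. Morel, \emph{The four operations on perverse motives}, J. Eur. Math. Soc. 26 (2024).
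\bibitem[Ko]{Kol} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Tracts in Math. 200, 2013.
\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-Archimedean analytic spaces}, in The unity of mathematics, Progr. Math. 244, 2006.
\bibitem[Mar]{Mar} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem[Ma1]{Mat00} D. Matsushita, \emph{Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds}, Math. Res. Lett. 7 (2000).
\bibitem[Ma2]{Mat16} D. Matsushita, \emph{On deformations of Lagrangian fibrations}, in K3 surfaces and their moduli, Progr. Math. 315, 2016.
\bibitem[Ng]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[OAI]{OAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026.
\bibitem[Pa]{Pat} S. Patrikis, \emph{Generalized Kuga--Satake theory and rigid local systems, II: rigid Hecke eigensheaves}, Algebra Number Theory 10 (2016).
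\bibitem[PS]{PS} Yu. Prokhorov and V. Shokurov, \emph{The first main theorem on complements: from global to local}, Izv. Math. 65 (2001).
\bibitem[Sa]{Sac} G. Sacc\`a, \emph{Compactifying Lagrangian fibrations}, arXiv:2411.06505.
\bibitem[Schl]{Schl} U. Schlickewei, \emph{On the Andr\'e motive of certain irreducible symplectic varieties}, Geom. Dedicata 156 (2012).
\bibitem[Schn]{Schn} C. Schnell, \emph{Hodge theory and Lagrangian fibrations on holomorphic symplectic manifolds}, arXiv:2303.05364.
\bibitem[Schw]{Schw} M. Schwald, \emph{Fujiki relations and fibrations of irreducible symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem[So]{Sol} A. Soldatenkov, \emph{Deformation principle and Andr\'e motives of projective hyperk\"ahler manifolds}, Int. Math. Res. Not. (2022).
\bibitem[TZ]{TZ} Z. Tang and H. Zou, \emph{Algebraic monodromy groups and the Mumford--Tate conjecture for hyper-K\"ahler varieties}, arXiv:2602.19835.
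\bibitem[Tu]{Tub} S. Tubach, \emph{On the Nori and Hodge realisations of Voevodsky motives}, arXiv:2309.11999.
\bibitem[Ve]{Ver} M. Verbitsky, \emph{Ergodic complex structures on hyperk\"ahler manifolds}, Acta Math. 215 (2015).
\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, 2004.
\end{thebibliography}

\end{document}
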